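# Crossed products by fiberwise essentially minimal homeomorphisms are approximately subhomogeneous

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herstedt proved that the crossed product of a fiberwise essentially minimal zero-dimensional system is an A𝕋-algebra. We remove the dimension hypothesis. On every compact metrizable space, such a crossed product is an inductive limit of subhomogeneous algebras, and its decomposition rank satisfies a sharp bound. This applies to every minimal homeomorphism, with no assumption of smoothness, mean dimension or 𝒵-stability, and so settles a problem raised by Elliott, Niu, Santiago and Tikuisis. We also characterize stable rank one for all systems of dimension at most one, and show that Herstedt's condition is necessary in dimension zero.

## 1. Introduction

Let $h$ be a homeomorphism of a nonempty compact metrizable space $X$, and let $A=C(X)\rtimes_h\mathbb Z$. We use Herstedt's definition [H], without his assumption that $\dim X=0$.

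**Definition.** The system $(X,h)$ is *fiberwise essentially minimal* if there are a closed set $Z\subset X$ and a continuous retraction $\psi:X\to Z$ with $\psi\circ h=\psi$, such that each fiber $X_z=\psi^{-1}(z)$ has a unique minimal set, and this minimal set contains $z$.

Every system with a unique minimal set is an example, with $Z$ a point. Periodic points are allowed.

A C\*-algebra is *subhomogeneous* if its irreducible representations have bounded dimension. It is *ASH* if it is an inductive limit of subhomogeneous algebras. For separable subhomogeneous $B$, put $\operatorname{tdim}B=\max_k\dim\operatorname{Prim}_k(B)$. Here $\operatorname{Prim}_k(B)$ is the locally compact Hausdorff space of classes of $k$-dimensional irreducible representations.

### Previous results

*Dimension zero.* The algebra $A$ is A𝕋 for minimal systems (Putnam [Pu]), for aperiodic essentially minimal systems (Herman–Putnam–Skau [HPS]), and for fiberwise essentially minimal systems (Herstedt [H]). Poon [Po] found the obstruction to stable rank one coming from several minimal sets; see also [BNS]. An and Liu [AnL] have extended Herstedt's real rank zero theorem to all aperiodic zero-dimensional systems.

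*Higher dimension.* The general structure theorems concern minimal systems.

- Irrational rotation algebras are A𝕋 (Elliott–Evans [EE]).
- Q. Lin and Phillips gave an ASH decomposition for minimal diffeomorphisms of compact manifolds; the proof is outlined in [LP].
- By classification theory, $A\otimes\mathcal Z$ is ASH for every minimal homeomorphism, and $A$ is ASH if the mean dimension is zero (H. Lin [Lin], Elliott–Niu [EN], and [ENST, Corollary B]). In general $A$ need not be 𝒵-stable [GK].
- Minimal homeomorphisms always give stable rank one [AL, LN].

Elliott, Niu, Santiago and Tikuisis [ENST, §4] ask for a direct proof that 𝒵-stable, "or even all", minimal ℤ-crossed products are locally subhomogeneous.

For arbitrary homeomorphisms of finite-dimensional spaces, Hirshberg and Wu [HW] bound the nuclear dimension of $A$ by a quadratic function of $\dim X$. The decomposition rank $\operatorname{dr}A$ can be infinite.

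### New results

**Theorem A.** *Let $(X,h)$ be fiberwise essentially minimal, and put $d=\max(\dim X,\ \dim Z+1)\le\infty$. Then $A$ is the closure of an increasing union of unital subhomogeneous C\*-subalgebras. Each of them is contained in a subhomogeneous C\*-subalgebra of $A$ with $\operatorname{tdim}\le d$. In particular, $A$ is ASH and $\operatorname{dr}A\le d$.*

**Corollary.** *The crossed product by any minimal homeomorphism of any compact metrizable space is ASH.*

**Theorem B.** *For an arbitrary system $(X,h)$, consider the following conditions.*

1. *$A$ has stable rank one.*
2. *Any two distinct minimal sets are separated by an invariant clopen set.*
3. *$(X,h)$ is fiberwise essentially minimal with $\dim Z=0$.*
4. *$A$ is an inductive limit of one-dimensional noncommutative CW complexes.*
5. *$A$ is an A𝕋-algebra.*

*Always $(5)\Rightarrow(4)\Rightarrow(1)\Rightarrow(2)\Leftrightarrow(3)$. If $\dim X\le1$, then (1)–(4) are equivalent. If $\dim X=0$, all five are equivalent.*

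Thus every crossed product $C(X)\rtimes\mathbb Z$ of stable rank one is ASH. Herstedt's theorem is $(3)\Rightarrow(5)$ in dimension zero, and we recover it from our construction. Section 8 shows that the bound $d$ and the restriction $\dim X\le1$ are sharp. It also shows that finite decomposition rank alone does not make $A$ locally subhomogeneous.

We follow Putnam's scheme [Pu]: close up two systems of Rokhlin towers, and compare the resulting unitaries by Berg's technique. In dimension zero the comparison takes place in a finite-dimensional algebra. In general it requires a homotopy with controlled support and with length independent of the towers. Lemmas 3 and 4 provide one of length at most $4\pi$. No classification theorem is used.

## 2. Preliminaries

Write $u$ for the canonical unitary and $\alpha=\operatorname{Ad}u$, so that $\alpha(f)=f\circ h^{-1}$. Represent $A$ faithfully on $\ell^2(X\times\mathbb Z)$ by
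$$f\delta_{x,n}=f(x)\delta_{x,n},\qquad u\delta_{x,n}=\delta_{hx,n+1}.$$
For $E\subset X$, put $H_E=\ell^2(E\times\mathbb Z)$. Let $G(E)$ be the closed group of unitaries of $A$ that are the identity on $H_{X\setminus E}$. Then $\alpha(G(E))=G(hE)$, and the groups of disjoint sets commute. "Near $E$" means "on a neighborhood of $E$".

In Sections 2–6 the system is fiberwise essentially minimal. The algebra $\mathcal C=\{c\circ\psi:c\in C(Z)\}$ is central in $A$, and each $H_{X_z}$ reduces $A$. We use four facts.

**(F1)** If $f\in C(X)$ is constant on $E\cap X_z$ for every $z$, then $f$ commutes with $G(E)$.

**(F2)** Both half-orbits $(h^jx)_{j>0}$ and $(h^jx)_{j<0}$ accumulate at $\psi(x)$, because their limit sets are nonempty closed invariant subsets of the fiber. By compactness, if $U$ is a neighborhood of a closed set $Z'\subset Z$, there is $r$ such that any $r$ consecutive points of an orbit in $\psi^{-1}(Z')$ include a point of $U$.

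**(F3)** If $E$ is closed and $a\in A$ vanishes on $H_E$, then $a\in\overline{A\,C_0(X\setminus E)}$. Indeed, the coefficients of the Fourier series $\sum u^na_n$ of $a$ vanish on $E$, and its Cesàro means converge to $a$.

**(F4)** If $J$ is an ideal in a separable subhomogeneous algebra $B$, then $\operatorname{tdim}B=\max(\operatorname{tdim}J,\operatorname{tdim}B/J)$. This follows from the countable closed sum theorem for covering dimension.

### Flat functions

Call $f\in C(X)$ *flat at $x$* if it agrees near $x$ with an element of $\mathcal C$. If $f$ is flat at $h^jz$, where $z\in Z$, then $f=f\circ h^j\circ\psi$ near $h^jz$.

Let $\mathcal D$ be the set of functions that are flat at every point of $\bigcup_{j\in\mathbb Z}h^jZ$. It is a unital \*-algebra, closed under continuous functional calculus. For $f\in\mathcal D$ and each $j$,
$$f\circ h^j=f\circ h^j\circ\psi\quad\text{near }Z.\tag{2.1}$$

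**Lemma 1.** *The algebra $\mathcal D$ is dense in $C(X)$. Given disjoint compact sets $E_0,E_1$, some $g\in\mathcal D$ with $0\le g\le1$ equals $0$ near $E_0$ and $1$ near $E_1$.*

*Proof.* Fix $f_0\in C(X)$ and $\varepsilon>0$, and enumerate the integers as $j_1,j_2,\dots$. We construct functions $f_k$ and compact sets $\emptyset=L_0\subset L_1\subset\cdots$ such that:

- $L_k$ is a neighborhood of $h^{j_k}Z$, and $f_k$ is flat at every point of $L_k$;
- $f_k=f_{k-1}$ near $L_{k-1}$, and $\|f_k-f_{k-1}\|\le2^{-k}\varepsilon$.

The function $\eta=f_{k-1}\circ h^{j_k}\circ\psi-f_{k-1}$ vanishes on $h^{j_k}Z$. It also vanishes on an open set $O\supset h^{j_k}Z\cap L_{k-1}$. Choose a continuous $\varphi:X\to[0,1]$ equal to $1$ near $h^{j_k}Z$ and to $0$ near $(L_{k-1}\setminus O)\cup\{|\eta|\ge2^{-k}\varepsilon\}$. Put $f_k=f_{k-1}+\varphi\eta$, and obtain $L_k$ by adding to $L_{k-1}$ a small compact neighborhood of $h^{j_k}Z$.

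The limit of the $f_k$ agrees with $f_k$ on $L_k$, so it belongs to $\mathcal D$. This proves density. For the second assertion, approximate a Urysohn function and apply functional calculus. ∎

### Towers

Let $g:X\to[0,1]$ be continuous. Join $x$ to $hx$ whenever $g(x)>0$. The classes of the resulting equivalence relation are the *$g$-towers*. Write $[E]_g$ for the union of the towers meeting $E$, and call $E$ *$g$-saturated* if $[E]_g=E$. In that case $H_E$ reduces $C(X)$ and $ug$. Since $\{g>0\}$ is open, the closure of a saturated set is saturated.

A *gate* is a function $g\in\mathcal D$ with $0\le g\le1$ that vanishes near $Z$. By (F2), the towers of a gate have bounded length, and $ug$ is nilpotent. The next lemma is the usual description of orbit-breaking subalgebras; compare [LP].

**Lemma 2.** *If $g$ is a gate, then $R_g=C^*(C(X),ug)$ is subhomogeneous, and $\operatorname{tdim}R_g\le\dim X$.*

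*Proof.* The algebra $R_g$ is the C\*-algebra of the tower relation, viewed as an open subgroupoid of $X\rtimes\mathbb Z$. The points in towers of length at least $m$ form an open saturated set. Let $X^{(m)}$ be the locally closed set of initial points of towers of length exactly $m$. Over these towers, the groupoid is the product of $X^{(m)}$ with the full equivalence relation on $m$ points. So $R_g$ has a finite composition series with subquotients $M_m(C_0(X^{(m)}))$. Apply (F4). ∎

For a finite set $F\subset\mathcal D$ and a gate $e\in F$, put
$$D(F,e)=C^*(\mathcal C,F,ue).$$
If a gate $e'$ equals $1$ on $\operatorname{supp}e$, then $ue=(ue')e$. So these algebras form a directed family. Let $\mathcal A$ be their union, without taking the closure. Every finite subset of $\mathcal A$ lies in some $D(F,e)$, where we may require $e=1$ outside any prescribed neighborhood of $Z$.

## 3. Closing towers with the Cayley transform

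Put $\kappa(t)=(t-i)(t+i)^{-1}=1-2i(t+i)^{-1}$. The map $K\mapsto\kappa(K)$ is a bijection from the bounded self-adjoint operators to the unitaries whose spectrum omits $1$.

**Lemma 3.** *Let $g$ be a gate, and set*
$$S=ug,\qquad K=i\big((1-S)^{-1}-(1-S^*)^{-1}\big),\qquad v_g=\kappa(K).$$
*Then $v_g\in C^*(1,S)$ is a unitary whose spectrum omits $1$, and $v_g=u$ on $H_{\{g=1\}}$.*

*Proof.* The inverses exist because $S$ is nilpotent, and $K=K^*$. From $1-S=(1-g^2)-(1-S^*)S$ we get
$$K(1-S)=i(1+S)-i(1-S^*)^{-1}(1-g^2).$$
For $\xi\in H_{\{g=1\}}$ this gives $K(1-u)\xi=i(1+u)\xi$, that is, $(K-i)\xi=(K+i)u\xi$. ∎

**Lemma 4.** *Let $v_1,v_2$ be unitaries on a Hilbert space whose spectra omit $1$. Then $v_2^*v_1=e^{ia}e^{ib}$, where $a,b\in C^*(v_1,v_2)$ are self-adjoint, have norm at most $2\pi$, and vanish on $\ker(v_1-v_2)$.*

*Proof.* Write $v_j=\kappa(K_j)$. Put
$$K_3=K_1+|K_2-K_1|,\qquad v_3=\kappa(K_3).$$
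Then $K_3\ge K_1$ and $K_3\ge K_2$.

Suppose $v_1\xi=v_2\xi$. Then $\eta:=(K_1+i)^{-1}\xi=(K_2+i)^{-1}\xi$, so $(K_2-K_1)\eta=0$. Hence $|K_2-K_1|\eta=0$ and $(K_3+i)\eta=\xi$. Thus $v_3\xi=v_1\xi=v_2\xi$.

Now let $j\in\{1,2\}$. The function $\kappa^{-1}(e^{i\theta})=-\cot(\theta/2)$ is strictly increasing on $(0,2\pi)$. So for small $\delta>0$ we have $e^{-i\delta}v_j=\kappa(K_j')$, where $K_j'\le K_j-c$ for some $c>0$. Consequently
$$v_3-e^{-i\delta}v_j=2i(K_j'+i)^{-1}(K_3-K_j')(K_3+i)^{-1}$$
is invertible, and the spectrum of $v_j^*v_3$ omits $e^{-i\delta}$.

Using the argument function with values in $(-\delta,2\pi-\delta)$, write $v_j^*v_3=e^{ia_j}$. Then $\|a_j\|\le2\pi$, and $a_j$ vanishes on every vector fixed by $v_j^*v_3$. Finally, $v_2^*v_1=e^{ia_2}e^{-ia_1}$. ∎

## 4. Markers

Fix $N\ge1$. Put $p=N!$ and
$$P=\{x:h^kx=x\text{ for some }1\le k\le N\}.$$
This set is closed and invariant. Call a set $E$ *sparse* if $E\cap h^kE=\emptyset$ for $1\le k\le N$. Sparse sets miss $P$. The set $Z\setminus P$ is sparse, because $z,h^kz\in Z$ implies $h^kz=\psi(h^kz)=z$.

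**Lemma 5.** *Let $U$ be an open neighborhood of $Z$. There is a sparse open set $Y$ with $Z\setminus P\subset Y\subset U$ and the following property.*

(†) *For every compact $E\subset X\setminus P$ and every open $V\supset Z$, there are compact sets $M\subset Y\cap V$ and $E^+\subset X\setminus P$ such that $[E]_g\cup h^{-1}[E]_g\subset E^+$ whenever $g$ vanishes on $M$.*

If $P=\emptyset$, any small neighborhood of $Z$ works. The construction below is needed only for periodic points.

*Proof.* Call a compact set $M\subset U$ *admissible* if $M\cup(Z\setminus P)$ is sparse. Equivalently, $M$ is sparse and misses $h^kZ$ for $0<|k|\le N$. An admissible set has an admissible compact neighborhood. It stays admissible when a compact subset of $Z\setminus P$ is added. Put $X'=\psi^{-1}(Z\cap P)$.

*Claim.* Let $M$ be admissible, let $C\subset X'\setminus P$ be compact, and let $V\subset U$ be a neighborhood of $Z$. There is a compact $M'\subset V$, meeting both half-orbits of every point of $C$, such that $M\cup M'$ is admissible.

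Choose a prime $q\ge2N+3$ and put
$$\Lambda=q\mathbb Z+\big([0,\tfrac12]\cup[N+\tfrac32,N+2]\big)\subset\mathbb R.$$
Then $\Lambda\cap(\Lambda+k)=\emptyset$ for $1\le k\le N$. Since $\Lambda+\mathbb Z=\mathbb R$ and $\gcd(p,q)=1$, every real $t$ satisfies $t+ip\in\Lambda$ for some $0\le i<q$.

Take a compact neighborhood $V_0\subset V$ of $Z\cap P$ that misses $\bigcup_{|k|\le N}h^kM$. Then $V_1=\bigcap_{i=0}^{q-1}h^{-ip}V_0$ is also a neighborhood of $Z\cap P$. Let $r$ be given by (F2) for $V_1$ and $Z\cap P$. Put $\ell=r+pq$ and $C_1=\bigcup_{|j|\le\ell}h^jC$.

Choose a continuous $\varphi:X'\to[0,1]$ equal to $0$ near $Z\cap P$ and to $1$ on $\bigcup_{k=0}^Nh^kC_1$. Following an idea of Lindenstrauss [Li], set
$$\tau(x)=\sum_{k\ge1}\prod_{j=1}^k\varphi(h^{-j}x)\qquad(x\in X').$$
By (F2) the sum has boundedly many nonzero terms. So $\tau$ is continuous, and $\tau(hx)=\varphi(x)(1+\tau(x))$. Define
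$$M'=C_1\cap V_0\cap\tau^{-1}(\Lambda).$$

For $x\in C_1$ and $1\le k\le N$ we have $\tau(h^kx)=\tau(x)+k$, so $M'$ is sparse. It misses $h^kM$ for $|k|\le N$ by the choice of $V_0$. It misses every $h^kZ$ because $h^kZ\cap X'\subset P$. So $M\cup M'$ is admissible.

Let $x\in C$. Each of the ranges $1\le j\le r$ and $-\ell\le j<-pq$ contains some $j$ with $h^jx\in V_1$. The points $h^{j+ip}x$, for $0\le i<q$, lie in $C_1\cap V_0$ and in the same half-orbit as $h^jx$. Their $\tau$-values are $\tau(h^jx)+ip$, so one of them lies in $M'$. This proves the claim.

Now exhaust $X\setminus P$ by increasing compact sets $C^{(k)}$, and let $V^{(k)}\subset U$ be a decreasing neighborhood basis of $Z$. Start with $M^{(0)}=\emptyset$. Apply the claim to $M^{(k-1)}$, $C^{(k)}\cap X'$ and $V^{(k)}$, and let $M^{(k)}$ be an admissible compact neighborhood of $M^{(k-1)}\cup M'\cup(Z\cap C^{(k)})$. Then $Y=\bigcup_kM^{(k)}$ is open and sparse, and $Z\setminus P\subset Y\subset U$.

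For every open $V\supset Z$, both half-orbits of every $x\notin P$ meet $Y\cap V$. This holds by construction if $x\in X'$, and by (F2) otherwise. Given $E$ as in (†), compactness therefore yields a compact $M\subset Y\cap V$ and an $r'$ such that both half-orbits of every point of $E$ meet $M$ within $r'$ steps. Take $E^+=\bigcup_{|j|\le r'}h^jE$. ∎

## 5. The approximation step

**Proposition 6.** *Let $D=D(F,e)$ and $\varepsilon>0$. There are an open set $V\supset Z$, unitaries $v,v',\gamma\in\mathcal A$, and an element $s\in\mathcal A$ with the following properties.*

(i) *The unitary $W^0=v'^*u$ lies in $G(V)$, the unitary $\gamma$ commutes with $D$, and $\|\gamma^*vW^0\gamma-u\|<\varepsilon$.*

(ii) *For every $W\in G(V)$ we have $vWe=ue$. Hence $B(W):=C^*(\mathcal C,F,s,vW)$ contains $D$.*

(iii) *For every $W\in G(V)$, the algebra $B(W)$ is contained in a subhomogeneous C\*-algebra $B^+\subset A$ with $\operatorname{tdim}B^+\le d$.*

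### Step 1: the choices

Fix $\delta>0$ with $4\pi\delta<\varepsilon$. Choose a continuous $\beta:X\to[0,1]$ with $\beta=1$ near $Z$ and $\beta e=0$. Define $t_j\in\mathcal C$ by
$$t_j=\max\Big(0,\ 1-\delta\sum_{i=1}^j\beta\circ h^i\circ\psi\Big)\qquad(j\ge0).$$
Then $t_0=1$, and by (F2) there is $N$ with $t_N=0$. Define $p$ and $P$ from this $N$ as in Section 4.

By (2.1), there is an open $U\supset Z$ on which $e=0$ and
$$f\circ h^j=f\circ h^j\circ\psi\qquad(f\in F,\ |j|\le p).\tag{5.1}$$
Put $O=\bigcup_{k=0}^{N-1}h^k(U\cap h^pU)$. Each periodic orbit is a minimal set and so meets $Z$. Hence $P\subset O$. For $f\in F$, (5.1) gives:
$$\alpha^p(f)=f\text{ on }O,\text{ and }\alpha^j(f)\text{ has finite range on each }O\cap X_z\text{ for }0\le j\le p.\tag{5.2}$$
Let $C$ be a compact neighborhood of $X\setminus O$ disjoint from $P$, so that $\overline{X\setminus C}\subset O$. Take $Y\subset U$ from Lemma 5.

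Apply (†) to $C$ and $U$, obtaining $M_1$ and $C^+$. Choose a relatively open $Z_1\subset Z$ with
$$Z\cap C^+\subset Z_1\subset\overline{Z_1}\subset Z\setminus P.$$
By Lemma 1, choose $g_1\in\mathcal D$ with $0\le g_1\le1$ that vanishes near $M_1\cup\overline{Z_1}$ and satisfies $L:=\operatorname{supp}(1-g_1)\subset Y$. By (F2), there is $n$ such that any $n$ consecutive points of an orbit in $\psi^{-1}(\overline{Z_1})$ include a zero of $g_1$.

Choose an open $V\supset Z$ with $\overline V\subset U$, so small that:

- **(V1)** $f\circ h^j=f\circ h^j\circ\psi$ on $\overline V$, for $f\in F\cup\{g_1\}$ and $|j|\le n$;
- **(V2)** $g_1=0$ on $\overline V\cap\psi^{-1}(\overline{Z_1})$;
- **(V3)** $\psi(\overline V\cap C^+)\subset Z_1$.

The first condition is possible by (2.1). The other two are possible because the compact sets $\operatorname{supp}g_1\cap\psi^{-1}(\overline{Z_1})$ and $C^+\setminus\psi^{-1}(Z_1)$ miss $Z$.

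Apply (†) to $L$ and $V$, obtaining $M_2$ and $L^+$. Since $Z\cap L^+\subset Z\setminus P\subset Y$, there is a gate $g_2$ equal to $0$ near $Z\cup M_2$ and to $1$ near $(X\setminus V)\cup(L^+\setminus Y)$. Choose $c\in C(Z)$ with $\{c\ne0\}=Z_1$. Define
$$g=g_1g_2,\qquad v=v_g,\qquad v'=v_{g_2},\qquad s=(c\circ\psi)\,ug.$$
Then $g$ is a gate, and $v,v',s\in\mathcal A$.

We have $g_2=1$ off $V$ and $g=1$ off $U$. Lemma 3 gives $W^0\in G(V)$ and
$$u^*vW\in G(U)\qquad(W\in G(V)).\tag{5.3}$$
Since $e=0$ on $U$, this proves (ii).

### Step 2: proof of (i)

The set $M=L\cup\big(L^+\cap\operatorname{supp}(1-g_2)\big)$ is a compact subset of $Y$. We claim that
$$v^*=v'^*\quad\text{on }H_{X\setminus hM}.$$
Let $\Sigma=[L]_{g_2}$. Since $g\le g_2$, it is saturated for both gates. Off $\Sigma$ they coincide, so $v=v'$ on the reducing subspace $H_{X\setminus\Sigma}$. If $x\in\Sigma\setminus hM$, then $h^{-1}x\in L^+\setminus M$, so both gates equal $1$ at $h^{-1}x$. By Lemma 3, both $v^*$ and $v'^*$ then agree with $u^*$ on $H_{\{x\}}$. This proves the claim.

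Apply Lemma 4 to $v'^*$ and $v^*$. We get $vv'^*=\exp(ia)\exp(ib)$, where $a,b\in\mathcal A$ are self-adjoint, have norm at most $2\pi$, and vanish on $H_{X\setminus hM}$. Put
$$w_j=\exp(it_ja)\exp(it_jb)\in G(hM)\cap\mathcal A,\qquad\gamma=\prod_{j=0}^{N-1}\alpha^j(w_j).$$
Then $w_0=vv'^*$, $w_N=1$, and $\|w_j-w_{j-1}\|\le4\pi\delta$.

The sets $hM,\dots,h^{N+1}M$ are pairwise disjoint. Therefore
$$\gamma\,\alpha(\gamma)^*=w_0\prod_{j=1}^N\alpha^j(w_jw_{j-1}^*),\tag{5.4}$$
and the factors have disjoint supports. So $\|\gamma\alpha(\gamma)^*-w_0\|\le4\pi\delta$. Multiplying on the right by $u$ gives $\|\gamma u\gamma^*-vW^0\|<\varepsilon$.

Next, $\gamma\in\mathcal A$. The compact set $\bigcup_{j=1}^Nh^jM$ misses both $P$ and $Y$, so it misses $Z$. Take a gate $e'$ equal to $1$ on it. Then, for $j<N$,
$$\alpha^j(w_j-1)=(ue')^j(w_j-1)(ue')^{*j}\in\mathcal A.$$

By (5.1) and (F1), $\gamma$ commutes with $F$, which contains $e$. Hence
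$$\gamma\,ue\,\gamma^*=\gamma\alpha(\gamma)^*\alpha(e)u.$$
To see that $\gamma$ commutes with $ue$, it suffices to check that each factor in (5.4) fixes the range of $\alpha(e)$ pointwise. For $w_0$ this holds because $\alpha(e)=0$ on $hM$. For the factor with index $j\ge1$, work in a fiber $X_z$.

- If $e(h^jz)=0$, then $\alpha(e)=0$ on $h^{j+1}M\cap X_z$, by (5.1).
- If $e(h^jz)\ne0$, then $\beta(h^jz)=0$. So $t_j=t_{j-1}$ on $X_z$, and the factor is the identity on $H_{X_z}$.

This proves (i).

### Step 3: proof of (iii)

Fix $W\in G(V)$. Let $E$ be the closure of $[V]_g$, and let $J$ be the ideal of $R_g$ generated by $C_0(X\setminus E)$. Since $E$ is saturated, $J$ vanishes on $H_E$. Since $V\subset E$, it follows that $(W-1)J=J(W-1)=0$. Also $\mathcal C$, $F$, $s$ and $v$ lie in $R_g$. So
$$B^+=B(W)+J$$
is a C\*-algebra containing $J$ as an ideal. By Lemma 2, $J$ is subhomogeneous with $\operatorname{tdim}J\le\dim X$.

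Put $E_z=E\cap X_z$. The subspace $H_{E_z}$ reduces $B^+$. Let $Q_z$ be the restriction of $B^+$ to it; this is a quotient of $B^+/J$.

An irreducible representation $\pi$ of $B^+/J$ restricts on $\mathcal C$ to evaluation at some $z$. We claim that $\pi$ factors through $Q_z$. The function
$$\varphi(x)=\operatorname{dist}(x,E)+\operatorname{dist}(\psi(x),z)$$
lies in $J+\mathcal C$, vanishes exactly on $E_z$, and is killed by $\pi$. If $y\in B^+$ vanishes on $H_{E_z}$, then $y=\lim_ky\varphi^{1/k}$ by (F3). So $\pi(y)=0$, as claimed.

Thus the continuous map $\operatorname{Prim}_k(B^+/J)\to Z$ has fibers $\operatorname{Prim}_k(Q_z)$. We will show:

(∗) *The irreducible representations of $Q_z$ have dimension at most $\max(n,p)$, and $\operatorname{tdim}Q_z\le1$.*

Granting this, $B^+/J$ is subhomogeneous. Hurewicz's theorem says that a compact metrizable space mapping continuously to $Z$ with fibers of dimension at most $1$ has dimension at most $\dim Z+1$. Apply it to compact subsets of the σ-compact space $\operatorname{Prim}_k(B^+/J)$. This gives $\operatorname{tdim}(B^+/J)\le\dim Z+1$, and (iii) follows from (F4).

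*Proof of (∗) when $z\in Z_1$.* By (V2), on the open invariant set $\psi^{-1}(Z_1)$ we have $g=g_1$, and every point of $V$ there is the last point of its tower. Writing $V_z=\overline V\cap X_z$, we obtain
$$E_z\subset\bigcup_{j=0}^{n-1}h^{-j}V_z.\tag{5.5}$$
Since $c(z)\neq0$ and $v\in C^*(1,ug)$, the algebra $Q_z$ is generated by the restrictions of $1$, $F$, $ug_1$ and $W$.

Let $m\ge1$ be least with $g_1(h^{-m}z)=0$. Then $m\le n$. By (V1) and (V2), $g_1$ vanishes on $V_z$ and on $h^{-m}V_z$, and it is a nonzero constant on $h^{-j}V_z$ for $0<j<m$. Hence $T=\bigcup_{j=0}^{m-1}h^{-j}V_z$ is a disjoint union, and it is a saturated subset of $E_z$.

Identify $H_T$ with $\mathbb C^m\otimes H_{V_z}$ using powers of $u$. Elements of $F$ become scalar diagonal matrices, and $ug_1$ becomes a weighted shift with nonzero scalar weights. Together with $1$, they generate $M_m\otimes1$. The unitary $W$ becomes $\operatorname{diag}(W',1,\dots,1)$, where $W'=W|_{H_{V_z}}$. So the restriction of $Q_z$ to $H_T$ is $M_m\otimes C^*(W')$, a quotient of $M_m(C(\mathbb T))$.

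On $H_{E_z\setminus T}$ we have $W=1$. The representation there is a direct sum of representations on single towers, each of dimension at most $n$. By (5.5) and (V1), the matrix entries of the generators lie in a fixed finite set. So only finitely many inequivalent summands occur, and this restriction is finite-dimensional.

Hence $Q_z$ is the direct sum of $M_m\otimes C^*(W')$ and a finite-dimensional algebra with blocks of size at most $n$.

*Proof of (∗) when $z\notin Z_1$.* By (V3), $Z'=Z\setminus\psi(\overline V\cap C^+)$ is an open neighborhood of $z$ in $Z$. Since $g$ vanishes on $M_1$, we have $[C]_g\subset C^+$. So $[V]_g\cap\psi^{-1}(Z')$ misses $C$, and therefore
$$E_z\subset\overline{X\setminus C}\subset O.$$

Put $\tilde u=vW$. By (5.1), (5.3) and (F1),
$$\tilde u\,\alpha^j(f)\,\tilde u^*=\alpha^{j+1}(f)\qquad(f\in F,\ 0\le j<p).$$
Let $\Delta$ be the unital C\*-algebra generated by the restrictions of these $\alpha^j(f)$ to $E_z$. By (5.2), $\Delta$ is commutative and finite-dimensional, and $\tilde u$ induces an automorphism of $\Delta$ whose $p$-th power is the identity.

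Since $s=0$ on $H_{X_z}$, the algebra $Q_z$ is generated by $\Delta$ and $\tilde u$. It is therefore a quotient of $\Delta\rtimes\mathbb Z$, which is a finite direct sum of algebras $M_k(C(\mathbb T))$ with $k\le p$. This proves (∗) and the proposition. ∎

## 6. Proof of Theorem A

Proposition 6 already gives local approximation. To obtain an increasing sequence we use the freedom in $W$.

Let $(f_k)$ be a sequence in $\mathcal D$ that is dense in $C(X)$. We choose algebras $D_k=D(F_k,e_k)$ inductively, with $F_k$ increasing and $f_k\in F_k$. Given $D_k$, apply Proposition 6 with $\varepsilon=2^{-k}$ to obtain $V_k,v_k,v_k',\gamma_k,s_k$ and $W_k^0=v_k'^*u$. Then choose $D_{k+1}$ to contain $v_k,v_k',\gamma_k,s_k$, with $e_{k+1}=1$ off $V_k$.

For $W\in G(V_k)$ put
$$u_k(W)=\gamma_k^*v_kW\gamma_k,\qquad B_k(W)=\gamma_k^*\,C^*(\mathcal C,F_k,s_k,v_kW)\,\gamma_k.$$
Since $\gamma_k$ commutes with $D_k$, we have
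$$u_k(W)e_k=ue_k,\qquad D_k\subset B_k(W)\subset C^*(D_{k+1},W).\tag{6.1}$$

For $W\in G(V_{k+1})$ define $\Phi_k(W)=v_k'^*u_{k+1}(W)$. By (6.1), $u_{k+1}(W)=u$ on $H_{X\setminus V_k}$. So $\Phi_k$ maps $G(V_{k+1})$ isometrically into $G(V_k)$. Moreover $\Phi_k(W)\in B_{k+1}(W)$, so (6.1) gives
$$B_k(\Phi_k(W))\subset B_{k+1}(W).\tag{6.2}$$

By (i), $\|\Phi_k(W^0_{k+1})-W_k^0\|<2^{-k-1}$. Hence the limits
$$W_k=\lim_{l\to\infty}\Phi_k\circ\cdots\circ\Phi_{l-1}(W_l^0)\in G(V_k)$$
exist. They satisfy $W_k=\Phi_k(W_{k+1})$ and $\|W_k-W_k^0\|\le2^{-k}$.

By (6.2), the algebras $B_k(W_k)$ increase. Their union contains every $f_k$ and the unitaries $u_k(W_k)$, and $\|u_k(W_k)-u\|\le2^{1-k}$. So the union is dense in $A$. By (iii), each $B_k(W_k)$ lies in a subhomogeneous subalgebra of $A$ with $\operatorname{tdim}\le d$. In particular it is itself subhomogeneous.

Finally, $\operatorname{dr}=\operatorname{tdim}$ for separable subhomogeneous algebras [W], and upper bounds on decomposition rank pass through local approximation. So $\operatorname{dr}A\le d$. ∎

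## 7. Proof of Theorem B

**(5)⇒(4)⇒(1).** Circle algebras are one-dimensional noncommutative CW complexes. Subhomogeneous algebras with $\operatorname{tdim}\le1$ have stable rank one [Br, Theorem 3.9], and stable rank one passes to inductive limits.

**(1)⇒(2).** This is the obstruction of [Po], in arbitrary dimension. Let $M_1\ne M_2$ be minimal sets, and consider the surjection
$$\rho:A\to(C(M_1)\rtimes\mathbb Z)\oplus(C(M_2)\rtimes\mathbb Z).$$
By (1), some invertible $a\in A$ satisfies $\|\rho(a)-(u,1)\|<1$. Thus $[\rho(a)]=([u],0)$ in $K_1$.

The Pimsner–Voiculescu boundary map $\partial:K_1(A)\to K_0(C(X))$ is natural for equivariant homomorphisms, takes values in the $\alpha_*$-invariant classes, and sends $[u]$ to $\pm[1]$ [PV]. So the rank of $\partial[a]$ is a continuous invariant function $X\to\mathbb Z$, equal to $\pm1$ on $M_1$ and to $0$ on $M_2$. Its zero set is the required clopen set.

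**(3)⇒(2).** Distinct minimal sets lie in distinct fibers, and clopen sets separate the points of $Z$.

**(2)⇒(3).** The indicator functions of the countably many invariant clopen sets define a continuous invariant map $\phi$ from $X$ onto a compact set $\Omega\subset\{0,1\}^{\mathbb N}$. By (2), each fiber $\phi^{-1}(t)$ contains exactly one minimal set $M_t$.

The map $t\mapsto M_t$ is lower semicontinuous. Indeed, suppose an open set $V$ meets $M_t$, and put $\tilde V=\bigcup_jh^jV$. The closed invariant set $\phi^{-1}(t)\setminus\tilde V$ contains no minimal set, so it is empty. Hence $\Omega\setminus\phi(X\setminus\tilde V)$ is a neighborhood of $t$. For $t'$ in it we have $M_{t'}\subset\tilde V$, so $M_{t'}$ meets $V$.

Michael's theorem [Mi] states that a lower semicontinuous map from a zero-dimensional compact metrizable space to the nonempty closed subsets of a complete metric space has a continuous selection. So there is a continuous $\sigma:\Omega\to X$ with $\sigma(t)\in M_t$. Take $Z=\sigma(\Omega)\cong\Omega$ and $\psi=\sigma\circ\phi$.

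For the remaining implications we use two standard results. One-dimensional noncommutative CW complexes, including circle algebras, are finitely generated and semiprojective [ELP]. Consequently, a separable C\*-algebra that is locally approximated by quotients of such complexes (respectively, of circle algebras) is an inductive limit of such complexes (respectively, is A𝕋) [Lo, §15.2].

**(3)⇒(4) when $\dim X\le1$.** Here $d=1$. By [ENST, Theorem C], a separable unital subhomogeneous algebra is locally approximated by noncommutative cell complexes of the same topological dimension. In dimension at most one these are one-dimensional noncommutative CW complexes [ENST, §2.1]. Now apply Theorem A.

**(3)⇒(5) when $\dim X=0$.** Locally constant functions are flat. So in Proposition 6 we may take $g_1$ and $g_2$ to be $\{0,1\}$-valued and $V$ to be clopen. Then $R_g$ is AF and $E$ is clopen, so $J$ is an AF direct summand of $B^+$.

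By Step 3, the other summand is a $C(Z)$-algebra with fibers $Q_z$, and each $Q_z$ is a quotient of a circle algebra. The fiber $Q_z$ is the inductive limit of the restrictions to clopen neighborhoods of $z$. By semiprojectivity, a surjection from a circle algebra onto $Q_z$ lifts over some such neighborhood. Over a smaller one, the image of the lift approximately contains any prescribed finite set.

Refining to a finite clopen partition of $Z$, we see that $B^+$ is locally approximated by quotients of circle algebras. Hence so is $A$. ∎

## 8. Sharpness

Both terms in $d$ are needed.

- If $h$ is the identity, then $Z=X$ and $A=C(Z\times\mathbb T)$, so $\operatorname{dr}A=\dim Z+1$.
- Let $k\ge1$, and let $X$ be the one-point compactification of $[0,1]^k\times\mathbb Z$, with the shift and $Z=\{\infty\}$. Then $C([0,1]^k)$ is a corner of $A$, so $\operatorname{dr}A=k=\dim X$.

For $k=2$ this corner does not have stable rank one, so neither does $A$. Thus $(3)\Rightarrow(1)$ fails in dimension two.

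In the last example, $X$ is a one-dimensional union of minimal sets, and all fibers but one are minimal.

**Proposition 7.** *Let $\theta_k\in(0,1/100)$ be irrational numbers decreasing to $0$. Put $X=\mathbb T\times(\{0\}\cup\{\theta_k:k\ge1\})$ and $h(\zeta,\theta)=(e^{2\pi i\theta}\zeta,\theta)$. Then $A$ is not locally approximated by subhomogeneous algebras.*

*Proof.* We use the winding number of Exel and Loring [EL]. Let $w$ be the coordinate function $\zeta$, so that $wuw^*u^*=e^{2\pi i\theta}$. If the statement fails, some unital subhomogeneous $B\subset A$ contains unitaries $u',w'$ within $1/100$ of $u,w$. Let $n$ bound the dimensions of its irreducible representations, and put
$$b=\tfrac1{2\pi i}\log(w'u'w'^*u'^*)\in B.$$

Join $u$ to $u'$ and $w$ to $w'$ by smooth unitary paths that stay within $1/100$ of their initial points. Their commutator $c_t$ satisfies $\|c_t-1\|<1$. For every tracial state $\tau$,
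$$\tfrac{d}{dt}\tau(\log c_t)=\tau(\dot c_tc_t^{-1})=0.$$
Hence $\tau(b)=\theta_k$ for the trace $\tau$ of the fiber $A_k$ of $A$ over $\theta_k$.

The extreme traces of a subhomogeneous algebra come from irreducible representations. So the image of $B$ in $A_k$ has an irreducible representation $\pi$ with $\operatorname{Tr}\pi(b)\ne0$. This trace is an integer, since a commutator of matrices has determinant $1$. Therefore the image of $b$ in $A_k$ has norm at least $1/n$, for every $k$.

But $b$ vanishes in the commutative fiber over $0$. This contradicts upper semicontinuity of the fiber norms. ∎

This algebra is a quotient of the C\*-algebra of the discrete Heisenberg group, which has finite decomposition rank [EGM]. So both algebras have finite decomposition rank, and neither is locally subhomogeneous.
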